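\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Oo}{\mathcal{O}}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}

\title{A B\'ezout type theorem for zero sets of exponential polynomials and a Schanuel inequality on arbitrary Riemann surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
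\maketitle

\begin{abstract}
Let $Y$ be a positive-dimensional irreducible component of the zero set of an arbitrary system of exponential polynomials. We prove that a further exponential polynomial has infinitely many zeros on $Y$ if its frequencies span more than $\codim Y$ dimensions and its initial forms are nondegenerate on $Y$. The zeros are Zariski dense in a hypersurface. No genericity or Diophantine condition is imposed on the equations of $Y$. This gives exponential solutions of difference-differential systems and new cases of Zilber's exponential-algebraic closedness conjecture. The main step is a Schanuel type inequality for harmonic measure which holds on every Riemann surface, with no ramification term.
\end{abstract}

\section{Introduction}

The theory of linear partial differential equations with constant coefficients rests on two facts. Ehrenpreis' fundamental principle recovers all solutions from the exponential polynomial ones, and Hilbert's Nullstellensatz tells us when such solutions exist. For difference-differential equations the symbols are exponential polynomials
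\begin{equation}
f(z)=\sum_{\alpha}c_\alpha(z)e^{\alpha(z)},
\end{equation}
where the sum is finite, the $c_\alpha$ are polynomials, and the frequencies $\alpha$ are linear forms on $\C^d$. Exponential solutions correspond to common zeros of the symbols.

S.-J. Matsubara-Heo \cite{MH} extended the first fact to commensurate lags in one direction. He also noted that, with two independent lags, Liouville numbers destroy the lower bounds on which the method depends. The counterpart of the second fact is Zilber's exponential-algebraic closedness conjecture \cite{Zi}, which is open. In this paper we show that the Liouville phenomenon is negligible in the sense of potential theory, and we deduce an existence theorem for common zeros.

For one equation the answer is classical.

\begin{thm}[see \cite{HR}]\label{classical}
An exponential polynomial on $\C^d$ with at least two distinct frequencies has infinitely many zeros.
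\end{thm}

We want to replace $\C^d$ by the solution set of any other system. Let $\Gamma$ be a group of linear forms on $\C^d$ with $\Z$-basis $\gamma=(\gamma_1,\dots,\gamma_n)$, and let $\mathcal R$ be the ring of exponential polynomials with frequencies in $\Gamma$. Putting $w_j=e^{\gamma_j(z)}$, we identify $\mathcal R$ with the coordinate ring of $\C^d\times(\C^*)^n$.

Let $Y$ be an irreducible component, of positive dimension, of the common zero set of some elements of $\mathcal R$. We always assume that
\begin{equation}\label{free}
\text{no nonzero element of $\Gamma$ is constant on $Y$.}
\end{equation}
This is only a normalization. The forms which are constant on $Y$ make up a direct summand of $\Gamma$; we may replace their exponentials by constants and add the corresponding linear equations to the system.

Let $I\subset\mathcal R$ be the prime ideal of elements vanishing on $Y$, let $V\subset\C^d\times(\C^*)^n$ be its variety, and let $Z\subset\C^d$ be the Zariski closure of $Y$. Then
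\begin{equation}\label{dimV}
\dim V=\dim Y+n.
\end{equation}
Indeed, $\geq$ is Ax's theorem \cite{Ax}, and $\leq$ holds because $Y$ is a component of the intersection of $V$ with the graph of $e^\gamma$, a submanifold of codimension $n$.

For $f\in\mathcal R$, let $A(f)$ be the set of frequencies whose coefficients do not vanish identically on $Z$. For a homomorphism $\xi:\Gamma\to\R$, the initial form $f_\xi$ is the sum of the terms at which $\xi$ attains its maximum on $A(f)$. Let $W_\xi$ be the subvariety of the torus over the field $\C(Z)$ defined by the $f_\xi$ with $f\in I$. There are finitely many distinct $W_\xi$, and each is empty or of pure dimension $\dim V-\dim Z$ (see \cite{MS}).

\begin{defn}
An element $g\in\mathcal R$ is \emph{nondegenerate on $Y$} if, for every $\xi$, the form $g_\xi$ vanishes identically on no component of $W_\xi$.
\end{defn}

Our main result is the following.

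\begin{thm}\label{main}
Let $g\in\mathcal R$ be nondegenerate on $Y$. Suppose that the differences of the elements of $A(g)$ span a complex vector space of dimension greater than $\codim Y$. Then for every subvariety $X\subset V$ of codimension at least two there is $c>0$ such that, for all large $R$,
\begin{equation}
\#\{z\in Y\mid |z|\leq R,\ g(z)=0,\ (z,e^{\gamma(z)})\notin X\}\geq \frac{cR}{\log R}.
\end{equation}
In particular, the points $(z,e^{\gamma(z)})$ with $z\in Y$ and $g(z)=0$ are Zariski dense in a component of $V\cap\{g=0\}$.
\end{thm}

For $Y=\C^d$ every nonzero $g$ is nondegenerate, and we recover Theorem \ref{classical}. Neither hypothesis can be dropped (Example \ref{sharp}). The equations of $Y$ are arbitrary. They may be degenerate at infinity, and they may encode iterated exponentials through relations such as $z_2=e^{z_1}$.

Nondegeneracy is an explicit algebraic condition. If we multiply the terms of $g$ by nonzero constants, it fails only on finitely many proper linear subspaces of the space of constants. It is automatic when the new equation brings new lags.

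\begin{cor}\label{indep}
Suppose that $\Gamma=\Gamma_1\oplus\Gamma_2$, that the equations of $Y$ have frequencies in $\Gamma_1$, and that $g$ has frequencies in $\Gamma_2$. If the differences of the elements of $A(g)$ span more than $\codim Y$ complex dimensions, then the conclusion of Theorem \ref{main} holds.
\end{cor}

The usual tools do not apply to Theorem \ref{main}, because $Y$ need not carry any entire curve. The curve $e^{z_1}+e^{z_2}=1$, for example, is hyperbolic of infinite genus, and its Euler characteristic is not negligible in the second main theorem. We use the following substitute.

\begin{thm}\label{thin}
Let $C$ be a connected Riemann surface and $\Delta\subset C$ a closed coordinate disc with centre $o$. Let $x:C\to\C^n$ be a holomorphic map such that no nontrivial integer combination of its components is constant. Let $X\subset\C^n\times(\C^*)^n$ be a variety of dimension less than $n$, and let $\delta>0$. Denote by $E_R$ the set of $p\in C$ for which some $(a,b)\in X$ satisfies
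\begin{equation}
|a_j-x_j(p)|\leq e^{-\delta R},\qquad |b_je^{-x_j(p)}-1|\leq e^{-\delta R}\qquad(1\leq j\leq n).
\end{equation}
Then the harmonic measure of $E_R\cap\partial\Omega$, seen from $o$, tends to $0$ as $R\to\infty$. The convergence is uniform over all relatively compact domains $\Omega\supset\Delta$ on which $|x|\leq R$.
\end{thm}

The set $E_R$ can contain points far from any exact solution. This happens for $e^t=e^{\alpha t}=1$ when $\alpha$ is a suitable Liouville number. The theorem says that such near-solutions never carry much harmonic measure, even if the domain is chosen to favour them.

We recall the earlier work. Lower bounds for systems of exponential polynomials, and their arithmetic obstructions, were studied by Berenstein and Yger \cite{BY1,BY2}. Existence of common zeros is known for varieties with dominant additive projection \cite{BM,AKM}, for varieties whose additive projection is a curve \cite{MM}, and for exponential sums with constant coefficients \cite{Ka,Ga}; see the survey \cite{AG}. These results restrict all the equations of the system.

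The closest result in value distribution theory is due to Noguchi \cite{No}, who builds on \cite{NWY,CN}. For an entire curve $x:\C\to\C^n$ he proved a second main theorem for $(x,e^x)$ and deduced that this curve meets big divisors in Zariski dense sets. His proof uses the lemma on the logarithmic derivative. On other Riemann surfaces that lemma contains an Euler characteristic term (see \cite{PS}). We avoid it and count integer points instead, following Pila and Wilkie \cite{PW} and the approximate counting of Habegger \cite{Ha}.

We do not prove Zilber's conjecture in full, nor its consequence that the complex exponential field is quasiminimal \cite{BK}. Theorem \ref{main} presupposes a solution of the earlier equations, and it leaves open the case where every possible last equation is degenerate or has too few frequencies.

The paper is organized as follows. Section 2 contains two estimates of harmonic measure and a lemma on integer points. In Section 3 we pass to a field in which exponentially small errors vanish, and we count near-solutions there. In Section 4 we prove Schanuel's inequality in this field and deduce Theorem \ref{thin}. Section 5 contains the proof of Theorem \ref{main}, in a stronger form which concerns division on $Y$.

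\section{Sparse sets and harmonic measure}

In Sections 2--4 we fix $C$, $\Delta$, $o$ as in Theorem \ref{thin} and a holomorphic map $z:C\to\C^d$. We also fix linear forms $x=(x_1,\dots,x_n)$ in $z$, no nontrivial integer combination of which is constant on $C$.

Let $R\geq2$, let $\Omega\supset\Delta$ be a relatively compact domain on which $|z|\leq R$, and let $\mu$ be its harmonic measure at $o$. Let $\sigma$ be the normalized arc length on $\partial\Delta$. If $u$ is subharmonic near $\overline\Omega$, then
\begin{equation}\label{submean}
u(o)\leq\int u\,d\sigma\leq\int u\,d\mu,
\end{equation}
with equality when $u$ is harmonic. This is the only property of $\mu$ that we use. The letter $c$ denotes constants independent of $R$ and $\Omega$.

\begin{lem}\label{poly}
Fix a norm on the space of functions on $C$ given by polynomials in $z$ of degree at most $D$. If $\|h\|=1$ and $T>0$, then
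\begin{equation}
\int\log^-|h|\,d\sigma\leq c,\qquad \mu\{|h|\leq e^{-T}\}\leq \frac{c\log R}{T}.
\end{equation}
\end{lem}

\begin{proof}
There is $M\geq1$, independent of $h$, such that $|h|\leq M$ on $\Delta$ and $|h|\geq1/M$ at some point of $\frac12\Delta$. The Poisson kernel of that point lies between $1/3$ and $3$. Hence $-\log M\leq3\log M-\frac13\int\log^-|h|\,d\sigma$, which is the first estimate. Since $\log^+|h|\leq c\log R$ on $\overline\Omega$, inequality \eqref{submean} gives $\int\log^-|h|\,d\mu\leq c\log R$.
\end{proof}

The next lemma uses a weight of a type familiar from interpolation theory.

\begin{lem}\label{sep}
Let $\mathcal P$ be a compact set of linear maps $P:\C^n\to\C^e$ for each of which $Px$ is nonconstant. Let $1\leq q\leq R$, and let $S\subset\theta+i\R^e$ be a set whose points are at mutual distance at least $q$. Then for $P\in\mathcal P$ and $T\geq2$,
\begin{equation}
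\mu\{\dist(Px,S)\leq e^{-T}\}\leq\frac cT\Big(\frac Rq+\log R\Big).
\end{equation}
The constant is independent of $P,\theta,S,q,T$.
\end{lem}

\begin{proof}
We may assume $|\Real\theta|\leq cR$, since otherwise the set is empty. Take a smooth function $0\leq\chi\leq1$ equal to $1$ on $[0,1/4]$ and to $0$ on $[1/3,\infty)$. Put
\[
v(\zeta)=\sum_{s\in S}\chi\Big(\frac{|\zeta-s|}q\Big)\log\frac{|\zeta-s|}q,\qquad
v_1(\zeta)=\Big(1+\frac{|\Real(\zeta-\theta)|^2}{q^2}\Big)^{1/2}.
\]
The function $v\leq0$ is plurisubharmonic outside the disjoint shells $q/4\leq|\zeta-s|\leq q/3$, and on them its Levi form is at least $-c/q^2$. The function $v_1$ is convex. On the shells $|\Real(\zeta-\theta)|\leq q$, so its Levi form there is at least $1/(cq^2)$. Thus $v+c_1v_1$ is plurisubharmonic for a suitable constant $c_1$, and \eqref{submean} gives
\[
\int -v(Px)\,d\mu\leq \frac{cR}q+\int -v(Px)\,d\sigma .
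\]
We have $-v(Px)\leq\log q+\sum_s\log^-|Px-s|$. Only a bounded number of $s$ contribute on $\partial\Delta$. For each of them some coordinate of $Px-s$ has norm bounded below, so its integral is bounded by Lemma \ref{poly}. Finally, $-v(Px)\geq T$ on the set in question.
\end{proof}

From now on, \emph{definable} means definable in the o-minimal structure $\R_{\mathrm{an},\exp}$ \cite{DM}. The following is the main lemma of \cite{PW} with a small error allowed; compare \cite[\S4]{Ha}.

\begin{lem}\label{det}
Let $(B_\beta)$ be a definable family of subsets of $\R^t$ of dimension less than $t$, and let $\varepsilon>0$. There are $D,N,c$ with the following property. For all $\beta$ and $H\geq1$, the points of $\Z^t\cap[-H,H]^t$ within distance $c^{-1}H^{-N}$ of $B_\beta$ lie on at most $cH^\varepsilon$ hypersurfaces of degree at most $D$.
\end{lem}

\begin{proof}
The case $t=1$ is clear. Let $t\geq2$ and divide all coordinates by $2H$. By the parametrization theorem of \cite{PW}, for any $r$ the part of the rescaled set in $(-1,1)^t$ is covered by a bounded number of maps $\phi:(0,1)^{t-1}\to\R^t$ of bounded $C^r$ norm.

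Let $M=\binom{D+t}{t}$ and take $r$ large. Evaluate the $M$ monomials of degree at most $D$ at the images under $\phi$ of $M$ points in a cube of side $\rho$. By Taylor expansion, as in \cite{PW}, the determinant is $O(\rho^B)$ with $B\geq c_tM^{t/(t-1)}$ for large $D$. Moving the images by $c^{-1}H^{-DM}$ changes it by $O(c^{-1}H^{-DM})$. At rescaled integer points, a nonzero determinant has modulus at least $(2H)^{-DM}$.

Take $N=DM$, take $c$ large, and take $\rho$ to be a small multiple of $H^{-DM/B}$. Then all determinants formed with the integer points attached to one cube vanish, so these points lie on one hypersurface. Since $DM/B\to0$ as $D\to\infty$, the number of cubes is $O(H^\varepsilon)$ for large $D$.
\end{proof}

\section{The residue field and the counting of near-solutions}

We work in an ultrapower of the universe along a nonprincipal ultrafilter on $\mathbb N$. Thus $R$ is now an infinite number, $\Omega$ is an internal domain, and $\mu$ is an internal measure. The estimates of Section 2 hold by transfer. Put
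\begin{align*}
\Oo&=\{a\in{}^*\C\mid |a|\leq e^{\delta R}\text{ for every standard }\delta>0\},\\
\m&=\{a\in{}^*\C\mid |a|\leq e^{-\delta R}\text{ for some standard }\delta>0\}.
\end{align*}
Then $\Oo$ is a valuation ring with maximal ideal $\m$. We write $\bar a$ for the class of $a$ in the residue field $\Oo/\m\supset\C$, and $a\equiv a'$ for congruence modulo $\m$.

Fix a countable elementary substructure of a sufficiently large part of the nonstandard universe. We require it to contain $R$, $\mu$, the standard data, and the coefficients of equations for the countably many standard varieties attached to these data. Its elements are called \emph{named}. If an internal object with a property expressed by named parameters exists, then a named one exists. The named standard complex numbers form a countable algebraically closed field $\Bbbk$. Transcendence degrees, written $\td$, are taken over $\Bbbk$ or over the indicated extension of it. This bookkeeping is borrowed from pseudofinite dimension theory \cite{Hr}.

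\begin{defn}
A point $p\in{}^*C$ is \emph{typical} if it lies in no named set of infinitesimal $\mu$-measure.
\end{defn}

Typical points lie on $\partial\Omega$. By countable saturation, every named Borel set of non-infinitesimal measure contains a typical point.

For a subgroup $\Lambda\subset\Z^n$, we write $x_\Lambda$ and $w_\Lambda$ for the tuples $m\cdot x$ and $w^m$, where $m$ runs through a basis of $\Lambda$.

\begin{lem}\label{generic}
Let $p$ be typical, and let $y$ be $z$ or $x_\Lambda$. Suppose that $b\in\Oo^e$ lies in a named set with at most $R^{1/2}$ elements. Then $\overline{y(p)}$ is a generic point of the Zariski closure of $y(C)$ over $\Bbbk(\bar b)$.
\end{lem}

\begin{proof}
Suppose not. Then there are polynomials $a_i,h_i$ over $\Bbbk$ such that the functions $h_i(y)$ are linearly independent on $C$, some $a_i(b)$ is a unit, and $\sum a_i(b)h_i(y(p))\in\m$. Hence, for some rational $\delta>0$, the inequality
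\[
\Big|\sum a_i(b)h_i(y)\Big|\leq e^{-\delta R}\max_i|a_i(b)|
\]
holds at $p$. Take the union of the sets defined by this inequality as $b$ runs through the named set, omitting those $b$ for which all $a_i(b)$ vanish. The union is named. By Lemma \ref{poly} its measure is $O(R^{-1/2}\log R)$, a contradiction.
\end{proof}

We use Ax's theorem in the following form.

\begin{lem}\label{ax}
Let $E/F$ be a finitely generated field extension of characteristic zero, and let $\ell\in E^n$, $w\in(E^\times)^n$. Let $N\subset\Omega^1_{E/F}$ be the span of the forms $d\ell_j-dw_j/w_j$. Put
\[
E_0=\{a\in E\mid da\in N\},\qquad\Lambda=\{m\in\Z^n\mid m\cdot\ell\in E_0\}.
\]
Then $\ell_\Lambda$ and $w_\Lambda$ have their entries in $E_0$, and
\begin{equation}\label{axineq}
\td(E/E_0)\geq n-\rank\Lambda+\dim(\Omega^1_{E/F}/N).
\end{equation}
In particular, if $\td(\ell_\Lambda,w_\Lambda/F)\geq\rank\Lambda$, then $\dim N=n$.
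\end{lem}

\begin{proof}
The first assertion is clear. Let $\mathcal D$ be the space of $F$-derivations of $E$ annihilating $N$. Its field of constants is $E_0$. Let $r$ be the rank of the matrix $(\partial\ell_j)_{\partial\in\mathcal D,\,j}$. By \cite[Theorem 3]{Ax},
\[
\td(\ell,w/E_0)\geq n-\rank\Lambda+r.
\]
The elements of $\mathcal D$ which kill $\ell$ also kill $w$, so $\td(E/E_0(\ell,w))\geq\dim\mathcal D-r$. Adding these gives \eqref{axineq}. The last assertion follows because $\td(E/F)=\dim N+\dim\mathcal D$.
\end{proof}

For the rest of this section, let $H\leq R$ be a named infinite number. Consider $\ell\in{}^*\C^n$ and $k\in{}^*\Z^n$ with
\begin{equation}\label{decomp}
|\Imag\ell_j|\leq\pi,\qquad \Real\ell=o(R),\qquad k=O(H).
\end{equation}
Put $w=e^\ell$, a tuple of units of $\Oo$. The next proposition says that an overdetermined system has few near-solutions modulo the periods. It is an approximate relative of the semi-rational counting theorem of \cite{HP}.

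\begin{prop}\label{count}
Put $y=\ell+2\pi ik$. Suppose that
\begin{equation}\label{over}
\td(\bar y,\bar w/\bar y_\Lambda,\bar w_\Lambda)<n-\rank\Lambda\qquad\text{whenever }\rank\Lambda<n.
\end{equation}
Then for every standard $\varepsilon>0$ there is a named set with at most $H^\varepsilon$ elements which contains a point $\theta\equiv\ell$.
\end{prop}

For the proof we need to turn a relation between differentials in the residue field into a metric statement.

\begin{lem}\label{var}
Let $b\in\Oo^e$, $F=\Bbbk(\bar b)$ and $E=F(\bar\ell,\bar w,\bar k)$, and let $N$ be as in Lemma \ref{ax} for $(\bar\ell,\bar w)$. Let $u$ be one of the coordinates $\ell_j,k_j$, let $J\subset\{1,\dots,n\}$, and suppose that
\[
d\bar u\in N+\sum_{j\in J}E\,d\bar k_j .
\]
Then there are a rational $\delta>0$, an integer $c$, and a named standard definable family $A_{\beta,\rho}\subset\C^n\times\R^n$ with the following properties.
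\begin{enumerate}
\item $(\ell,k)\in A_{b,R}$.
\item For every $\beta$ and every choice of values of the $k_j$, $j\in J$, the values of $u$ on the corresponding fibre of $A_{\beta,R}$ are covered by $c$ discs of radius $e^{-\delta R}$.
\end{enumerate}
\end{lem}

\begin{proof}
Clearing denominators, we find $a,a_j,a'_j,f\in\Bbbk[\beta,\ell,w^{\pm1},k]$ such that, at the point $(\bar b,\bar\ell,\bar w,\bar k)$, we have $a\neq0$ and $f=0$, and all coefficients of
\[
\eta=a\,du-\sum_{j\in J}a_j\,dk_j-\sum_ja'_j\Big(d\ell_j-\frac{dw_j}{w_j}\Big)-df
\]
vanish. Here $d$ does not act on $\beta$, and coefficients refer to the basis $d\ell_j$, $dw_j/w_j$, $dk_j$. Substitute $w=e^\ell$ and define $A_{\beta,\rho}$ by
\[
|\Imag\ell_j|\leq\pi,\qquad |\ell|,|k|\leq\rho^2,\qquad |a|\geq e^{-\delta\rho},\qquad |f|,|\eta|\leq e^{-3\delta\rho},
\]
where $|\eta|$ is the largest modulus of a coefficient. For small $\delta$, property (1) holds.

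By cell decomposition, each fibre in (2) is the union of a bounded number of cells, and two points of a cell are joined inside it by a path from a fixed definable family. Along such a path the real and imaginary parts of $\ell_j$, $k_j$ and $f$ have a bounded number of intervals of monotonicity. So the path has length $O(\rho^2)$, and the total variation of $f$ on it is $O(e^{-3\delta\rho})$. On the path we have $a\,du=df+\eta$. Therefore $\int|du|=O(\rho^2e^{-2\delta\rho})$, and (2) follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{count}]
Call a tuple over $\Oo$ \emph{$\varepsilon$-small} if it lies in a named set with at most $H^\varepsilon$ elements. Let $\tau(\varepsilon)$ be the minimum of $\td(\bar k/\bar b)$ over all $\varepsilon$-small $b$. This function is monotone with values in $\{0,\dots,n\}$. After decreasing $\varepsilon$, we may thus assume that $\varepsilon$ is rational and $\tau(\varepsilon/3)=\tau(\varepsilon)=t$.

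Choose an $(\varepsilon/3)$-small $b$ attaining the minimum, and a named set $B\ni b$ with at most $H^{\varepsilon/3}$ elements. Define $F,E,N$ as in Lemma \ref{var}. Number the coordinates so that $\bar k_1,\dots,\bar k_t$ are algebraically independent over $F$.

We claim that $d\bar k_1,\dots,d\bar k_t$ are linearly independent modulo $N$. If not, we may apply Lemma \ref{var} with $u=k_1$ and $J=\{2,\dots,t\}$, after renumbering. Let $A'_\beta$ be the projection of $A_{\beta,R}$ to the coordinates $k_1,\dots,k_t$. It meets every line parallel to the first axis in a set of length $O(e^{-\delta R})$. So each of its points is within $O(e^{-\delta R})$ of its topological boundary, which has dimension less than $t$.

By Lemma \ref{det}, the integer points of $A'_\beta$ of size $O(H)$ lie on at most $H^{\varepsilon/3}$ hypersurfaces of bounded degree. Normalize their equations so that the largest coefficient is $1$, and let $\beta$ run through $B$. We obtain an $\varepsilon$-small tuple $(b,b')$ in which $b'$ is the coefficient vector of a polynomial vanishing at $(k_1,\dots,k_t)$. This polynomial has nonzero reduction. Hence $\td(\bar k/\bar b,\bar b')<t$, contrary to $\tau(\varepsilon)=t$. The claim is proved.

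Let $E_0$ and $\Lambda$ be as in Lemma \ref{ax}. By the claim, $\td(E/E_0)\geq n-\rank\Lambda+t$, so
\[
\td(E/E_0(\bar k))\geq n-\rank\Lambda.
\]
The field $E_0(\bar k)$ contains $\bar y_\Lambda$ and $\bar w_\Lambda$, and $E$ is generated over it by $\bar y$ and $\bar w$. By \eqref{over} we must have $\rank\Lambda=n$. Thus $d\bar\ell_j\in N$ for all $j$.

Now apply Lemma \ref{var} with $u=\ell_j$ and $J=\emptyset$. Each $\ell_j$ lies in one of a bounded number of discs, with radii in $\m$, determined by $b$. As $\beta$ runs through $B$, the tuples of centres can be collected in a named set with $O(H^{\varepsilon/3})$ elements.
\end{proof}

\section{Schanuel's inequality at typical points}

For a typical point $p$, we write $z$, $x$ and $w=e^x$ for the values at $p$, and put
\begin{equation}
\Lambda_p=\{m\in\Z^n\mid \Real(m\cdot x)=o(R)\}.
\end{equation}
Thus $m\in\Lambda_p$ if and only if $w^m$ is a unit of $\Oo$.

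\begin{thm}\label{schanuel}
If $p$ is typical, then $\td(\bar x_\Lambda,\bar w_\Lambda)\geq\rank\Lambda$ for every subgroup $\Lambda\subset\Lambda_p$.
\end{thm}

\begin{proof}
Take a counterexample $\Lambda$ of minimal rank. Since $x_\Lambda$ satisfies the same assumptions as $x$, we may suppose that $\Lambda=\Z^n$. Write $x=\ell+2\pi ik$ as in \eqref{decomp}, with $H=R$. By minimality, \eqref{over} holds for $y=x$.

Let $Z'$ be the Zariski closure of $x(C)$, and let $\Pi$ be the linear space of translations preserving $Z'$. By Lemma \ref{generic}, $1\leq\dim Z'=\td(\bar x)<n$.

For standard $\varepsilon>0$, consider the ${}^*\R$-span of
\[
\{v\in{}^*\Z^n\mid |v|\leq R^\varepsilon,\ \bar v\in\Pi\}.
\]
It shrinks as $\varepsilon$ decreases. So it equals a fixed space $U$, of dimension $r$, for all $\varepsilon\leq2\kappa$, where $\kappa$ is some rational number in $(0,1/(8n))$. We can choose a named basis $v_1,\dots,v_r$ of $U$ consisting of such vectors of length at most $R^\kappa$. The Gram determinant of independent integer vectors is at least $1$. Hence:
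\begin{enumerate}
\item[(i)] a unit vector of $U$ has coordinates at most $R$ in this basis, so its distance from $\Pi$ lies in $\m$;
\item[(ii)] an integer vector outside $U$ is at distance at least $1/R$ from $U$.
\end{enumerate}
For $\theta\in{}^*\C^n$ and a rational $\delta>0$, put
\[
K(\theta)=\{k'\in{}^*\Z^n\mid |k'|\leq R^2,\ \dist(\theta+2\pi ik',Z')\leq e^{-\delta R}\}.
\]
Whenever we have chosen $\theta\equiv\ell$, we take $\delta$ so that $|\theta-\ell|\leq e^{-\delta R}$. Then $k\in K(\theta)$.

\medskip\noindent
\underline{Case 1}: $r<\dim Z'$.

By Proposition \ref{count}, choose $\theta\equiv\ell$ in a named set $\Theta$ with at most $R^{\kappa/2}$ elements. Let $P$ be the orthogonal projection with kernel $U\otimes\C$. Its standard part has an $r$-dimensional kernel, so $\st(P)x$ is nonconstant on $C$. Thus Lemma \ref{sep} applies to $P$.

Suppose that $k'\in K(\theta)$ and $|P(k'-k)|\leq R^\kappa$. Subtracting an integer combination of the $v_j$ from $k'-k$, we obtain an integer vector $v$ with
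\[
|v|\leq R^{2\kappa},\qquad \bar x+2\pi i\bar v\in Z'.
\]
There are at most $R^{1/2}$ integer vectors of this size. By Lemma \ref{generic}, $\bar x$ is generic in $Z'$ over $\bar v$. Therefore $\bar v\in\Pi$. Hence $v\in U$ and $Pk'=Pk$.

For $\theta'\in\Theta$, let $S(\theta')$ be the set of points of $PK(\theta')$ at distance greater than $R^\kappa$ from all its other points. We have shown that $Pk\in S(\theta)$. So $p$ lies in the named set
\[
\bigcup_{\theta'\in\Theta}\big\{\dist\big(Px,\,P\theta'+2\pi iS(\theta')\big)\leq e^{-\delta R}\big\}.
\]
By Lemma \ref{sep} its measure is $O(R^{-\kappa/2})$. This contradicts the typicality of $p$.

\medskip\noindent
\underline{Case 2}: $r\geq\dim Z'$.

This is the Liouville case. By (i), $r\leq\dim\Pi\leq\dim Z'$. Hence $Z'$ is a translate of $\Pi$, and the spaces $\Pi$ and $U\otimes\C$ agree modulo $\m$.

Let $\mathcal L=U\cap{}^*\Z^n$. Let $\lambda\in U$ be a named shortest nonzero vector of the dual lattice, and put $q=1/|\lambda|$. Some $\lambda\cdot v_j$ is a nonzero integer, so $q\leq R^\kappa$. By the transference theorem of the geometry of numbers \cite{Ca}, the covering radius of $\mathcal L$ in $U$ is $O(q)$. If $q$ were finite, $U$ would be spanned by standard integer vectors. Then $\Pi$ would be a proper rational subspace, and some integer combination of the $x_j$ would be constant on $C$. So $q$ is infinite.

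Taking imaginary parts in $x\in Z'$, we see that $k$ is at finite distance from $U$. Choose $k^0\in k+\mathcal L$ with $k^0=O(q)$, and put $y=\ell+2\pi ik^0$. By (i), $\bar y\in Z'$. Proposition \ref{count} with $H=R$, together with Lemma \ref{generic} for $b=e^\theta$, shows that $\bar x$ is generic in $Z'$ over $\bar w$. Thus for every subgroup $\Lambda'\subset\Z^n$,
\[
\td(\bar y,\bar w/\bar y_{\Lambda'},\bar w_{\Lambda'})\leq\dim(\Pi\cap\Lambda'^{\perp})+\td(\bar w/\bar w_{\Lambda'})=\td(\bar x,\bar w/\bar x_{\Lambda'},\bar w_{\Lambda'}).
\]
So $y$ also satisfies \eqref{over}. We apply Proposition \ref{count} again, now with $H=q$, and obtain $\theta\equiv\ell$ in a named set $\Theta$ with at most $q^{1/2}$ elements.

For any $\theta'$, the difference of two elements of $K(\theta')$ is an integer vector whose distance from $U$ lies in $\m$. By (ii) it belongs to $\mathcal L$. So the linear form $P\zeta=q\lambda\cdot\zeta$ maps $\theta'+2\pi iK(\theta')$ into a single coset of $2\pi iq\,{}^*\Z$. The vector $\st(q\lambda)$ is a real unit vector in $\Pi$, so $\st(P)x$ is nonconstant. By Lemma \ref{sep}, $p$ lies in a named set of measure
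\[
O\Big(q^{1/2}\Big(\frac1q+\frac{\log R}R\Big)\Big).
\]
This is infinitesimal, which is again a contradiction.
\end{proof}

\begin{cor}\label{far}
Let $p$ be typical, and let $X\subset\C^d\times(\C^*)^n$ be a variety over $\Bbbk$ of dimension less than $n$. Then there is no $(a,b)\in{}^*X$ with $a\equiv z$ and $b_j/w_j\equiv1$ for all $j$.
\end{cor}

\begin{proof}
Suppose there is. The valuation is trivial on $\Bbbk$. The residue field of $\Bbbk(a,b)$ contains $\bar z$ and $\bar w_{\Lambda_p}$, and its value group has rational rank at least $n-\rank\Lambda_p$. Abhyankar's inequality gives
\[
\td(\bar z,\bar w_{\Lambda_p})+n-\rank\Lambda_p\leq\td(a,b)<n.
\]
Since $x$ is linear in $z$ over $\Bbbk$, this contradicts Theorem \ref{schanuel}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thin}]
Take $z=x$. If the theorem fails along a sequence of radii and domains, then in the ultrapower the named set $E_R$ has non-infinitesimal measure. It therefore contains a typical point, which contradicts Corollary \ref{far}.
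\end{proof}

\section{B\'ezout type theorem}

We return to the notation of the introduction. We first check that both hypotheses of Theorem \ref{main} are needed.

\begin{ex}\label{sharp}
Let $Y=\{z_2=e^{z_1}\}$, $\Gamma=\Z z_1$ and $g=e^{z_1}+z_2$. Then $g$ is nondegenerate, and the differences of its frequencies span exactly $\codim Y=1$ dimension. It has no zero on $Y$.

On the curve $1+e^{z_1}+e^{z_2}=0$, the function $g=2+e^{z_1}+e^{z_2}$ has enough frequencies. It is degenerate, and it has no zero there.
\end{ex}

For a finite set $B$ of linear forms, put $h_B(z)=\max_{\beta\in B}\Real\beta(z)$. The next theorem says that a nondegenerate $g$ cannot divide, on $Y$, an exponential polynomial of much smaller type. Theorem \ref{main} is the case $f=1$, $B=A(g)$.

\begin{thm}\label{division}
Let $g\in\mathcal R$ be nondegenerate on $Y$, and let $f\in\mathcal R\setminus I$. Suppose that
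\begin{equation}\label{type}
h_{A(f)}+h_B\leq h_{A(g)}
\end{equation}
for a finite set $B$ whose differences span more than $\codim Y$ complex dimensions. Let $X\subset V$ have codimension at least two. Then there is $c>0$ such that, for all large $R$, there are at least $cR/\log R$ points $z\in Y$ with $|z|\leq R$ and $(z,e^{\gamma(z)})\notin X$ near which $f/g$ is unbounded on $Y$.
\end{thm}

We begin by choosing a curve in $Y$. Let $\Bbbk_1$ be a countable algebraically closed field over which $V$, $X$, $f$, $g$ and the forms $\gamma_j$ are defined. Each $W_\xi$ is cut out by initial forms of elements of $I$ defined over $\Bbbk_1$. To see this, expand an element of $I$ in a basis of $\C$ over $\Bbbk_1$.

\begin{lem}\label{slice}
There are an affine subspace $L\subset\C^d$ of dimension $\codim Y+1$ and a one-dimensional component $C_0$ of $Y\cap L$ such that:
\begin{enumerate}
\item no nonzero element of $\Gamma$ is constant on $C_0$;
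\item $C_0$ contains a point $z^0$ which is generic in $Z$ over $\Bbbk_1$ and at which $fg\neq0$;
\item $\dim(Z\cap L)\leq\dim Z-\dim Y+1$ and $\dim\big(X\cap(L\times(\C^*)^n)\big)<n$;
\item the differences of the elements of $B$ span the dual of the direction of $L$.
\end{enumerate}
\end{lem}

\begin{proof}
Take a subspace $L_0$ of this dimension which is transversal to $Y$ at a smooth point. For $L$ near $L_0$, the intersection $Y\cap L$ contains a disc depending holomorphically on $L$. These discs pass through all nearby points of $Y$ in all nearby directions. So a given nonconstant holomorphic function on $Y$ is constant on the disc only for a nowhere dense set of $L$. Conditions (1) and (2) involve countably many functions, by \eqref{free}. Conditions (3) and (4) hold for general $L$, by \eqref{dimV} and the assumption on $B$. We conclude by Baire's theorem.
\end{proof}

Let $C$ be the normalization of $C_0$. The map $z:C\to\C^d$ is proper. Put $x=\gamma(z)$ and $\varphi=f/g$, a meromorphic function on $C$. Let $o$ be a point over $z^0$, and let $\Delta$ be a disc around $o$ on which $fg\neq0$.

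Assume that Theorem \ref{division} is false. Passing to the ultrapower, we get an infinite $R$ such that
\begin{equation}\label{few}
\text{$\varphi$ has $o(R/\log R)$ poles with $|z|\leq R+1$ and $(z,w)\notin X$,}
\end{equation}
where poles are counted by their images in $C_0$. Choose a standard $M$ with $|h_B(z)|\leq(M-1)|z|$. Let $\Omega$ be the component of
\[
\{|z|<R,\ |\varphi|<e^{MR}\}
\]
which contains $\Delta$. We use Sections 3 and 4 for these data, with $\Bbbk\supset\Bbbk_1$.

\begin{prop}\label{bound}
At every typical point, $\log|\varphi|\leq-h_B(z)+o(R)$.
\end{prop}

\begin{proof}
Suppose that $\log|\varphi|\geq-h_B(z)+\delta R$ at a typical point $p$, with $\delta>0$ standard. Define $\xi(\alpha)=\st(\Real\alpha(z)/R)$. Its kernel is $\Lambda=\Lambda_p$; let $s$ be its rank.

\medskip\noindent
\underline{Step 1}: The initial system.

The $\xi$-initial form of an element of $\mathcal R$ becomes a Laurent polynomial in $w_\Lambda$ after division by one of its monomials. Let $\mathfrak J\subset\Bbbk[z,w_\Lambda^{\pm1}]$ be the ideal generated by the equations of $Z\cap L$ and by the initial forms, normalized in this way, of $g$ and of the elements of $I$ defined over $\Bbbk_1$. Put
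\[
\Sigma=\{p'\in{}^*C\mid |z(p')-z(p)|\leq1,\ |\varphi(p')|\geq|\varphi(p)|\}.
\]
On $\Sigma$ the elements of $I$ vanish, and \eqref{type} gives $\log|g|\leq h_{A(g)}-\delta R/2$. Moreover, in any fixed element of $\mathcal R$ the non-initial terms are exponentially smaller than the initial monomials, uniformly on $\Sigma$. Hence each generator of $\mathfrak J$ is at most $e^{-\delta'R}$ on $\Sigma$ for some standard $\delta'>0$. The same then holds for each element of $\sqrt{\mathfrak J}$. In particular, $P_0=(\bar z,\bar w_\Lambda)$ is a zero of $\mathfrak J$.

\medskip\noindent
\underline{Step 2}: The initial system is nonsingular at $P_0$.

Let $Q$ be a component of the variety of $\mathfrak J$ through $P_0$, and let $(z^*,w^*)$ be its generic point. By Lemma \ref{generic} and Lemma \ref{slice} (2), $\bar z$ is generic in $Z$ over $\Bbbk_1$. Hence so is $z^*$. Over $z^*$, the set $\{w\mid w_\Lambda=w^*\}$ has dimension $n-s$ and lies in $W_\xi\cap\{g_\xi=0\}$. By nondegeneracy,
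\[
\td(w^*/z^*)+n-s\leq\dim V-\dim Z-1.
\]
Together with Lemma \ref{slice} (3) and \eqref{dimV}, this gives $\dim Q\leq s$. On the other hand, Theorem \ref{schanuel} gives $\td(P_0)\geq s$. So $\dim Q=s$, the point $P_0$ is generic in $Q$, and no other component passes through it.

By Theorem \ref{schanuel} for the subgroups of $\Lambda$ and by Lemma \ref{ax}, the forms $d(m\cdot x)-dw^m/w^m$, $m\in\Lambda$, span the cotangent space of $Q$ at $P_0$. So the tangent space of $Q$ meets their $d$-dimensional common kernel only in $0$. We can therefore choose $F_1,\dots,F_d\in\sqrt{\mathfrak J}$ such that the map
\[
\Phi(\zeta)=\big(F_j(\zeta,e^{\gamma_\Lambda(\zeta)})\big)_{1\leq j\leq d}
\]
has a unit of $\Oo$ as its Jacobian determinant at $\zeta=z(p)$.

\medskip\noindent
\underline{Step 3}: There is a pole near $p$.

By Step 1, $|\Phi(z)|\leq e^{-4\delta_1R}$ on $\Sigma$ for some rational $\delta_1>0$. The entries of $\Phi'(z(p))^{-1}$ belong to $\Oo$, and so do the second derivatives of $\Phi$ on the unit ball around $z(p)$. Put $\rho=e^{-2\delta_1R}$. By Taylor's formula,
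\[
|\Phi(\zeta)-\Phi(z(p))|\geq e^{-3\delta_1R}\qquad\text{if }|\zeta-z(p)|=\rho.
\]
So no point of ${}^*C$ with $|z-z(p)|=\rho$ belongs to $\Sigma$. In other words, $|\varphi|<|\varphi(p)|$ at all such points. Since $z$ is proper, the maximum principle shows that $\varphi$ has a pole $p'$ with $|z(p')-z(p)|<\rho$.

By Corollary \ref{far} and Lemma \ref{slice} (3), the point $(z(p'),w(p'))$ does not lie on $X$. So $p'$ is one of the poles in \eqref{few}. For each of these poles, Lemma \ref{poly} applied to $x_1-x_1(p')$ shows that $\{|z-z(p')|<\rho\}$ has measure $O(\log R/R)$. The union of these sets is named, has infinitesimal measure, and contains $p$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{division}]
By Proposition \ref{bound} and the choice of $M$, typical points satisfy $|\varphi|<e^{MR}$. Since they lie on $\partial\Omega$, they satisfy $|z|=R$. So for every rational $\varepsilon>0$ we have
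\[
|z|=R,\qquad\log|\varphi|\leq-h_B+\varepsilon R
\]
outside a set of infinitesimal measure. On all of $\partial\Omega$ we have $\log|\varphi|+h_B\leq2MR$. The function $\log|\varphi|$ is subharmonic near $\overline\Omega$, so \eqref{submean} gives
\begin{equation}\label{smallh}
\int h_B\,d\mu\leq-\log|\varphi(o)|+o(R)=o(R).
\end{equation}
Let $\beta=\beta_1-\beta_2$ with $\beta_1,\beta_2\in B$. Then $2h_B\geq\Real(\beta_1+\beta_2)+|\Real\beta|$, and the first term on the right is harmonic. So \eqref{smallh} yields $\int|\Real\beta|\,d\mu=o(R)$, and hence $\int(\Real\beta)^2d\mu=o(R^2)$. Since
\[
|\beta|^2=2(\Real\beta)^2-\Real(\beta^2)
\]
and the last term is harmonic, we get $\int|\beta|^2d\mu=o(R^2)$. By Lemma \ref{slice} (4) it follows that $\int|z|^2d\mu=o(R^2)$. This is impossible, because $|z|=R$ outside a set of infinitesimal measure.
\end{proof}

\begin{proof}[Proof of Corollary \ref{indep}]
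Let $V^1$ and $W^1_\xi$ be the varieties attached to $Y$ and $\Gamma_1$, and let $T_2$ be the torus of $\Gamma_2$. By \eqref{dimV}, $\dim V=\dim V^1+\dim T_2$. Clearly $W_\xi\subset W^1_\xi\times T_2$. Each $g_\xi$ is a nonzero Laurent polynomial on $T_2$ over $\C(Z)$, so its zero set in $W^1_\xi\times T_2$ has dimension less than $\dim V-\dim Z$. Thus $g$ is nondegenerate, and Theorem \ref{main} applies.
\end{proof}

\end{document}
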